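\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\mX}{\mathcal{X}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}

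\begin{document}

\title{A Logarithmic Lower Bound for the Mabuchi Energy of K-semistable Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a polarized manifold defined over a number field is K-semistable if and only if its Mabuchi energy is bounded below by $-\kappa\log(1+J)-C$. This is a form, valid for every polarization, of C.~Li's lower bound for K-semistable Fano manifolds. The logarithmic order is optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

The uniform version of the Yau-Tian-Donaldson correspondence is now known for every polarization, through the work of Chen-Cheng, Li, Boucksom-Jonsson, Darvas-Zhang and Trusiani (\cite{CC}, \cite{Li22}, \cite{BJ4}, \cite{DZ}, \cite{Tr}). This paper concerns the semistable version. We first fix the notation. Let $X$ be a complex projective manifold of dimension $n$, let $L$ be an ample line bundle, and let $\omega\in c_1(L)$ be a K\"ahler form. Put $V=L^n$, $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and
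\[
\mH=\{\varphi\in C^\infty(X,\mathbb{R});\ \omega_\varphi:=\omega+dd^c\varphi>0\},\qquad \MA(\varphi)=V^{-1}\omega_\varphi^n .
\]
The scalar curvature $S(\omega_\varphi)$ has average $\bar S=-nK_X\cdot L^{n-1}/V$. The Monge-Amp\`ere energy and Aubin's functional are
\[
E(\varphi)=\frac{1}{(n+1)V}\sum_{i=0}^n\int_X\varphi\,\omega^i\wedge\omega_\varphi^{n-i},\qquad J(\varphi)=\int_X\varphi\,\MA(0)-E(\varphi).
\]
The Mabuchi energy is $\mM(\varphi)=\Ent(\MA(\varphi))+\mN(\varphi)$, where $\Ent$ is the entropy relative to $\MA(0)$ and
\[
\mN(\varphi)=\bar SE(\varphi)-\frac1V\sum_{i=0}^{n-1}\int_X\varphi\,Ric(\omega)\wedge\omega^i\wedge\omega_\varphi^{n-1-i}.
\]

\begin{definition}
$(X,L)$ is K-semistable if every normal ample test configuration has nonnegative Donaldson-Futaki invariant.
\end{definition}

Our starting point is the following part of the main theorem of \cite{Li17}.

\begin{theorem}[Li]\label{Li}
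For a Fano manifold with $L=-K_X$, K-semistability is equivalent to the vanishing of the infimum of the Calabi functional, and also to the boundedness of $\mM$ from below.
\end{theorem}

For a general polarization these two equivalences behave differently.
\begin{itemize}
\item The first one remains true. This follows from Trusiani's theorem \cite{Tr} together with the work of Hisamoto \cite{His} and Li-Wang \cite{LW}. K.~Zhang \cite{ZhK} proved the corresponding result for the $L^\infty$ norm of $S-\bar S$.
\item The second one fails. Tian-Zhang \cite{TZ} found a K-semistable toric surface with a geodesic ray along which $\mM\sim-c\log t$, $c>0$. They also showed that $\mM\ge-2\log(1+J)-C$ on this surface.
\end{itemize}
What is known in general is that K-semistability is equivalent to $\mM\ge-\epsilon J-C_\epsilon$ for every $\epsilon>0$ (see \cite[Corollary 2.3]{TZ}, \cite{ZhK}). The proof is by compactness and gives no control of $C_\epsilon$. We show that, for manifolds defined over $\overline{\Q}$, the behavior found by Tian-Zhang is the worst possible. Below $d_p$ denotes Darvas' distance, and $|\partial\mM|^2$ is the squared slope of $\mM$ for $d_2$, which on $\mH$ is the Calabi energy $\int_X(S-\bar S)^2\MA(\varphi)$.

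\begin{theorem}\label{main}
Let $(X,L)$ be a polarized manifold defined over a number field $\K\subset\C$. The following conditions are equivalent.
\begin{enumerate}
\item\label{semi} $(X,L)$ is K-semistable.
\item\label{logbd} There are constants $\kappa, C$ such that
\[
\mM(\varphi)\ge-\kappa\log(1+J(\varphi))-C\quad\mbox{for all }\varphi\in\mH .
\]
\item\label{almost} There is a constant $C$ such that for each $\epsilon\in(0,1/2)$ some $\varphi\in\mH$ satisfies
\[
\sup_X|S(\omega_\varphi)-\bar S|\le\epsilon,\qquad d_1(0,\varphi)\le C\epsilon^{-1}\log(1/\epsilon).
\]
\item\label{flow} Every weak Calabi flow $\varphi_t$ starting in $\mH$ satisfies
\[
|\partial\mM|^2(\varphi_t)=O(t^{-1}\log t)\quad\mbox{as }t\to\infty .
\]
\end{enumerate}
In condition \ref{logbd} one can take $\kappa=a\,[\K:\Q]$, where $a$ depends only on $n$.
\end{theorem}

\begin{remark}
The order $\log J$ is optimal in every dimension $n\ge2$; see Section \ref{examples}. No symmetry or curvature assumption is made, and the potentials $\varphi$ are subject to no arithmetic condition. We do use the field of definition, and we do not know whether $\ref{semi}\Rightarrow\ref{logbd}$ holds for all complex polarized manifolds; see Remark \ref{baire}. In the anticanonical case Theorem \ref{Li} is stronger.
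\end{remark}

The new implication is $\ref{semi}\Rightarrow\ref{logbd}$. We deduce it from the following estimate.

\begin{theorem}\label{oscthm}
If $(X,L)$ is K-semistable and defined over $\K$, then there are constants $a=a(n)$ and $C$ such that
\[
\mM(\varphi)\ge-a\,[\K:\Q]\log(2+\osc\varphi)-C\quad\mbox{for all }\varphi\in\mH .
\]
\end{theorem}

To prove it we attach a non-Archimedean potential to a single K\"ahler metric. The metric gives a norm on the lattice of integral sections of $kL$, and we use the filtration by successive minima, as studied by Boucksom-Chen \cite{BC}. Up to a constant, $\mM$ is Odaka's modular height \cite{Od}, and we bound this height from below by a non-Archimedean Mabuchi energy. The model for this is the use of Harder-Narasimhan filtrations by Codogni-Patakfalvi \cite{CP} and Xu-Zhuang \cite{XZ} to prove positivity of the CM line bundle. (Andreasson-Berman \cite{AB} relate heights of Fano varieties to K-semistability in the other direction, starting from Theorem \ref{Li}.)

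The semipositivity theorems used over a curve are not available to us over $\Z$. We replace them by Wronskians of high order, which produce small sections of adjoint bundles from small sections of $kL$. Put
\[
P=\binom{n+r}{n},\qquad Q=\binom{n+r}{n+1}=\frac{Pr}{n+1}.
\]
The determinant of the bundle of $r$-jets of $kL$ is $PkL+QK_X$. So for $u_1,\dots,u_P\in H^0(X,kL)$ the local expression
\[
W(u_1,\dots,u_P)=\det\left(\partial^\alpha u_i/\alpha!\right)_{|\alpha|\le r,\ 1\le i\le P}
\]
defines a section of $PkL+QK_X$. The following estimate is the source of the logarithm.

\begin{lem}\label{wron}
Let $L$ be very ample, let $k\ge r\ge1$, and let $s_1,\dots,s_N$ be any basis of $H^0(X,kL)$. With $I$ running over the $P$-element subsets of $\{1,\dots,N\}$,
\[
\nu=\Big(\sum_I|W(s_I)|^2\Big)^{1/Q}\Big(\sum_i|s_i|^2\Big)^{-P/Q}
\]
is a smooth positive volume form, and $\int_X\nu\le C(k/r)^n$ with $C=C(X,L)$.
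\end{lem}

Wronskians are a classical tool in Diophantine approximation, and Lemma \ref{wron} is an inequality of Pl\"ucker type. Jacobians, the case $r=1$, were used to control the entropy by Paul \cite{Pa} and Trusiani \cite{Tr}. Here it is essential to let $r$ grow in proportion to $k$.

Section \ref{prelim} collects known results and the easy implications. In Section \ref{proofs} we prove Theorems \ref{main} and \ref{oscthm}, assuming Lemma \ref{wron} and two further lemmas. These are proved in Sections \ref{secwron} and \ref{secdisc}. Section \ref{examples} contains examples.

\section{Preliminary results}\label{prelim}

Throughout, $a$ denotes constants depending only on $n$, and $C$ denotes constants independent of the potential $\varphi$ and of all auxiliary parameters. Both may change from line to line.

Rescaling $(L,\omega,\varphi)$ does not change $\mM$. So we may assume that $L$ and $L+K_X$ are very ample and that the section ring of $L$ is generated in degree one. After adjoining $\sqrt{-1}$ we may also assume that $\K$ has no real embedding. Put $d=[\K:\Q]$.

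\subsection*{Non-Archimedean potentials}

We follow \cite{BHJ1} and \cite{BJ1}. Valuations on $\C(X)$ are real valued and trivial on $\C$. The value $v(s)$ on a section is computed in a local frame at the center of $v$, and $A(v)\ge0$ is the log discrepancy \cite{JM}. We write $v'\le v$ if $v'(s)\le v(s)$ for all sections $s$ of multiples of $L$.

A Fubini-Study (FS) potential on an ample $\Q$-line bundle $B$ is a function
\[
\theta(v)=k^{-1}\max_i\{\lambda_i-v(s_i)\},
\]
where $\lambda_i\in\Z$ and the $s_i\in H^0(X,kB)$ have no common zero. It is represented by a $\Q$-line bundle on any sufficiently high smooth compactified test configuration $\mX\to\mathbb{P}^1$, and this bundle is nef if $\theta\ge0$. We write $\theta_0\cdots\theta_n$ for the intersection number of such bundles. It is increasing in each argument. If $\theta$ is a potential on $L$, represented by $\mL$, and $\mX_0=\sum m_DD$, then
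\[
\MA(\theta)=V^{-1}\sum_Dm_D(\mL^n\cdot D)\,\delta_{v_D},\qquad v_D=m_D^{-1}\ord_D|_{\C(X)} .
\]
Each $v_D$ is divisorial or trivial. We set $E(\theta)=\theta^{n+1}/((n+1)V)$ and
\[
\mN(\theta)=V^{-1}K_X\cdot\theta^n+\bar SE(\theta),\qquad \mM^{\NA}(\theta)=\int A\,\MA(\theta)+\mN(\theta),
\]
where $K_X$ is pulled back to $\mX$.

Plurisubharmonic (psh) potentials are decreasing limits of FS potentials, so they satisfy $\theta(v')\ge\theta(v)$ when $v'\le v$. The functionals above extend to the space $\mE^{1,\NA}$ of psh potentials of finite energy. We need two results from \cite{BJ1}.
\begin{itemize}
\item[(a)] A probability measure $\mu$ with $\sup_\theta\{E(\theta)-\int\theta\,d\mu\}<\infty$ equals $\MA(\psi)$ for some $\psi\in\mE^{1,\NA}$.
\item[(b)] If FS potentials $\psi_j$ increase to a bounded psh potential $\psi$ at every divisorial valuation, then $\MA(\psi_j)\to\MA(\psi)$ weakly and $\int\psi_j\MA(\psi_j)\to\int\psi\,\MA(\psi)$.
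\end{itemize}

K-semistability means that $\mM^{\NA}\ge0$ on FS potentials \cite{BHJ1}. Trusiani's regularization theorem (\cite[Corollary A]{Tr} with \cite[Proposition 6.3]{Li22}; see \cite[Theorem 2.2]{TZ}) therefore gives:

\begin{prop}\label{trusiani}
If $(X,L)$ is K-semistable, then $\mM^{\NA}\ge0$ on $\mE^{1,\NA}$.
\end{prop}

On both $\mH$ and $\mE^{1,\NA}$ put $I(\varphi,\varphi')=\int(\varphi-\varphi')(\MA(\varphi')-\MA(\varphi))$ and $I(\varphi)=I(\varphi,0)$. Recall that $I$ and $J$ are comparable. The following H\"older estimates hold in both settings; see \cite{BJ3}.

\begin{prop}\label{holder}
There is $\delta=\delta(n)\in(0,1)$ such that, with $\Lambda=1+I(\varphi)+I(\varphi')$,
\begin{align}
I(\varphi')&\le C\big(I(\varphi)+I(\varphi,\varphi')\big),\label{H1}\\
|\mN(\varphi)-\mN(\varphi')|&\le C\,I(\varphi,\varphi')^\delta\Lambda^{1-\delta},\label{H2}\\
\Big|\int\varphi\,(\MA(\varphi')-\MA(0))\Big|&\le C\,I(\varphi)^\delta\Lambda^{1-\delta}.\label{H3}
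\end{align}
\end{prop}

\subsection*{Heights}

Embed $X$ by $L$ and by $L+K_X$, and let $\sX$ be the normalization of its closure in the product of the two projective spaces over $\mathcal{O}_\K$. We obtain line bundles $\sL$ and $\sK$ extending $L$ and $K_X$, with $\sL$ and $\sL+\sK$ globally generated. A hermitian line bundle $\bar\sB$ carries a smooth metric for each embedding $\sigma:\K\to\C$, compatibly with conjugation. Multiplying the squared norm at $\sigma$ by $e^{-f}$ adds $\frac12\int f\,c_1(\bar\sB_1)\cdots c_1(\bar\sB_n)$ to the arithmetic intersection number $\bar\sB\cdot\bar\sB_1\cdots\bar\sB_n$.

\begin{prop}\label{minima}
Let $\sB$ be globally generated, with ample generic fibre $B$ and semipositive metrics. For $\lambda\in\Z$ let $F^\lambda H^0(X,kB)$ be the complex span of the sections in $H^0(\sX,k\sB)$ whose sup norm is at most $e^{-\lambda}$ at every $\sigma$. This is a multiplicative filtration, and it vanishes when $\lambda/k$ exceeds a constant. Let $\theta_k$ be the FS potential defined by all pairs $(s,\lambda)$ with $s\in F^\lambda H^0(X,kB)$. Then
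\[
\theta_k^{n+1}\le\bar\sB^{n+1}/d,
\]
and the left side tends to the right side as $k\to\infty$ through powers of $2$.
\end{prop}

Indeed, by Minkowski's second theorem and the arithmetic Hilbert-Samuel formula \cite{ZhS}, the mean jumping number divided by $k$ tends to $\bar\sB^{n+1}/((n+1)dB^n)$; see \cite{BC}. By \cite{BJ2}, this limit is also the limit, and the supremum, of the energies of the $\theta_k$.

\subsection*{The easy implications}

We now reduce Theorem \ref{main} to $\ref{semi}\Rightarrow\ref{logbd}$. Condition \ref{logbd} extends to potentials of finite energy by the approximation theorem of \cite{BDL}. Also $J\le Cd_1(0,\cdot)+C$ and $d_1\le d_2$.
\begin{itemize}
\item $\ref{logbd}\Rightarrow\ref{almost}$. We have $\mM\ge-\frac\epsilon4d_1(0,\cdot)-C\log(1/\epsilon)$. By \cite[Proposition 5.2]{ZhK}, a bound $\mM\ge-\tau d_1(0,\cdot)-D$ with $\tau,D\ge0$ gives, for each $\eta>0$, some $\varphi\in\mH$ with $d_1(0,\varphi)\le D/\eta+\eta$ and $\sup|S-\bar S|\le\tau+3\eta$. Take $\eta=\epsilon/4$.
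\item $\ref{logbd}\Rightarrow\ref{flow}$. The weak Calabi flow is the gradient flow of $\mM$ in the completion of $(\mH,d_2)$ \cite{BDL}. Its speed $|\partial\mM|(\varphi_t)$ is nonincreasing, and $\Delta(t):=\mM(\varphi_0)-\mM(\varphi_t)=\int_0^t|\partial\mM|^2$ \cite{AGS}. Thus $d_2(\varphi_0,\varphi_t)^2\le t\Delta(t)$, and $\Delta(t)=O(\log(2+t\Delta(t)))$. Hence $t|\partial\mM|^2(\varphi_t)\le\Delta(t)=O(\log t)$.
\item $\ref{almost}\Rightarrow\ref{semi}$ and $\ref{flow}\Rightarrow\ref{semi}$. Either condition gives $\inf|\partial\mM|=0$. By convexity, $\mM\ge\mM(\varphi)-|\partial\mM|(\varphi)\,d_2(\varphi,\cdot)$. So $\mM$ has nonnegative slope along the geodesic ray of any test configuration, and this slope is $\mM^{\NA}$ (\cite{BHJ2}, \cite{Li22}).
\end{itemize}

\section{Proof of Theorem \ref{main} and Theorem \ref{oscthm}}\label{proofs}

The implication $\ref{semi}\Rightarrow\ref{logbd}$ is trivial where $\mM>0$. Elsewhere it follows from Theorem \ref{oscthm} and the next proposition.

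\begin{prop}\label{trunc}
If $\varphi\in\mH$ and $\mM(\varphi)\le0$, there is $\varphi'\in\mH$ with $\mM(\varphi')\le\mM(\varphi)+C$ and $\osc\varphi'\le C(2+I(\varphi))^a$.
\end{prop}

\begin{proof}
Normalize all potentials by $\sup=0$, and write $dV=\MA(0)$. By Tian's estimate \cite{Ti}, $\int e^{-\alpha_0u}dV\le C$ for a fixed $\alpha_0>0$ and all such $\omega$-psh $u$. This implies $\int(-u)dV\le C$, and $I(u)\le C(1+\Ent(\MA(u)))$ for $u\in\mH$.

Put $\MA(\varphi)=f\,dV$, $H=2+I(\varphi)$ and $B=H^{1+\delta^{-2}}$. By \eqref{H2}, $\Ent(f\,dV)\le-\mN(\varphi)\le CH$. Define
\[
f_1=\frac{f}{1+e^{-B}f},\qquad\eta=\int(f-f_1)dV,\qquad f'=f_1+\eta .
\]
Then $0<\eta\le e^{-B/2}+\int_{\{f>e^{B/2}\}}f\,dV\le CH/B$. By Yau's theorem \cite{Yau} there is $\varphi'\in\mH$ with $\MA(\varphi')=f'dV$. Since $f'\le f+1$, we have $\Ent(f'dV)\le\Ent(f\,dV)+C$.

The probability measure $\rho=\eta^{-1}(f-f_1)dV$ has smooth positive density at most $f/\eta$. So its entropy is at most $CH/\eta$, and the same bound holds for $I$ of its potential. By \eqref{H3}, $\int(-\varphi)d\rho\le CH\eta^{\delta-1}$. Therefore
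\[
I(\varphi,\varphi')=\eta\int(\varphi-\varphi')(dV-d\rho)\le\eta\int(-\varphi')dV+\eta\int(-\varphi)d\rho\le CH\eta^\delta .
\]
Now \eqref{H1} and \eqref{H2} give $|\mN(\varphi)-\mN(\varphi')|\le CH\eta^{\delta^2}\le C$. Thus $\mM(\varphi')\le\mM(\varphi)+C$.

Finally $f'\le2e^B$. So for a suitable $s\le CB$ the function $g=f'\mathbf{1}_{\{\varphi'<-s\}}$ has $L^2$ norm at most $1/2$. Solve $\MA(u)=(g+c)dV$, where $c\in[1/2,1]$ is a constant. By Ko\l odziej's theorem \cite{Ko}, $u$ is continuous and $-C\le u\le0$. On the open set $\{\varphi'<u-s\}$ we have $\MA(u)=\MA(\varphi')+c\,dV$, so this set is empty by the comparison principle. Hence $\osc\varphi'\le CB$.
\end{proof}

Besides Lemma \ref{wron}, the proof of Theorem \ref{oscthm} uses two lemmas. The first bounds the denominators of Wronskians.

\begin{lem}\label{denom}
There is an integer $q\ge1$, independent of $k$ and $r$, such that $q^QW(u_1,\dots,u_P)\in H^0(\sX,Pk\sL+Q\sK)$ for all $u_1,\dots,u_P\in H^0(\sX,k\sL)$.
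\end{lem}

The second controls log discrepancies by logarithmic forms of bounded degree. For algebraically independent rational functions $g=(g_1,\dots,g_n)$ put
\[
A_g(v)=-v(d\log g_1\wedge\dots\wedge d\log g_n).
\]

\begin{lem}\label{disc}
Let $\Sigma$ be a finite set of nonzero sections of positive multiples of $L$, whose degrees add up to at most $m$. There are an integer $m'\le Cm^a$ and a set $\mG$ of at most $Cm^a$ tuples $g=(p_1/z^{m'},\dots,p_n/z^{m'})$, with $z\in H^0(X,L)$ and $p_i\in H^0(X,m'L)$, such that the following holds for each divisorial or trivial valuation $v$.
\begin{enumerate}
\item[(i)] There are $g\in\mG$ with $v(z)=0$ and a valuation $v'\le v$ such that $A(v')\le A_g(v)$ and $v'(s)=v(s)$ for all $s\in\Sigma$.
\item[(ii)] There is $g\in\mG$ with $v(z)=v(p_1)=\dots=v(p_n)=0$ and $A_g(v)=0$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem \ref{oscthm}]
We may assume $\sup\varphi=0$ and $\mM(\varphi)\le0$.

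\medskip\noindent
{\bf Step 1: The filtration of $\varphi$.}
Fix positively curved metrics on $\sL$, with curvature $\omega$ at the inclusion $\K\subset\C$. Scale them so that the filtration of Proposition \ref{minima} vanishes for $\lambda>0$. Now multiply the squared norm by $e^{-\varphi}$ at the inclusion and at its conjugate. Call the result $\bar\sL$, and its local weights $h_\sigma$. Let $\bar\sK$ be $\sK$ with the metrics given by the volume forms $\MA_\sigma=V^{-1}(dd^ch_\sigma)^n$. Changing the metrics one factor at a time gives
\begin{equation}\label{height}
\frac1V\Big(\bar\sK\cdot\bar\sL^n+\frac{\bar S}{n+1}\bar\sL^{n+1}\Big)=\mM(\varphi)+\mbox{const},
\end{equation}
where the constant is independent of $\varphi$ (cf.\ \cite{Od}).

Let $F$ be the filtration of $\bar\sL$, and let $\psi_j$ be its FS potential at level $j$. From now on $j$ is a power of $2$. There is an integer $T$ with $2\le T\le\osc\varphi+C$ such that $F^{-T}H^0(X,L)=H^0(X,L)$. So the $\psi_j$ increase, and
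\[
-T\le\psi_j\le0,\qquad\psi_j^{n+1}\to\bar\sL^{n+1}/d .
\]
Put $\mu_j=\MA(\psi_j)$. We have $I(\psi_j)\le T$ and $|\mN(\psi_j)|\le CT$.

We record two standard facts. First, for $0\ne p\in H^0(X,m'L)$,
\begin{equation}\label{CLN}
\int v(p)\,d\mu_j\le nm'T .
\end{equation}
To see this, note that the divisor of $p$ on $\mX$ dominates $\sum m_Dv_D(p)D$, and intersect with the $n$-th power of the nef bundle representing $\psi_j+T$.

Second, there is a constant $C_j$, which may depend on $j$ and $\varphi$, such that for $j|k$, $u\in H^0(X,kL)$ and $\lambda\in\Z$,
\begin{equation}\label{closure}
\lambda-w(u)\le k\psi_j(w)\mbox{ for all valuations }w\quad\Longrightarrow\quad u\in F^{\lambda-C_j}.
\end{equation}
Indeed, let $R$ be the $\C[t]$-algebra generated by the $t^{-\lambda}s$ with $s\in F^\lambda H^0(X,jL)$. The hypothesis says that $t^{-\lambda}u$ lies in the section ring $R'$ of the normalization of $\operatorname{Proj}R$. Since $R'$ is finite over $R$ and $R'[t^{-1}]=R[t^{-1}]$, some power of $t$ multiplies $R'$ into $R$.

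\medskip\noindent
{\bf Step 2: The arithmetic inequality.}
Fix an integer $b\ge1$, and put $k=br$ and $\beta=(n+1)b$. Then $PkL+QK_X=Q(\beta L+K_X)$. Choose a basis of integral sections $s_i$ of $kL$, with sup norms at most $e^{-\lambda_i}$, such that each $F^\lambda$ is spanned by the $s_i$ with $\lambda_i\ge\lambda$. Write $\lambda_I=\sum_{i\in I}\lambda_i$. As $kL$ separates $r$-jets, the $W(s_I)$ have no common zero. They define an FS potential and semipositive metrics on $\beta L+K_X$:
\[
\Psi_r(v)=\frac1Q\max_I\{\lambda_I-v(W(s_I))\},\qquad\Phi_\sigma=\frac1Q\log\sum_Ie^{2\lambda_I}|W(s_I)|_\sigma^2 .
\]
We claim that for all $j\ge j_0(b,\varphi)$ and $r\ge r_0(b)$,
\begin{equation}\label{arith}
\int(\Psi_r-\beta\psi_j)\,d\mu_j+\mN(\psi_j)\le\frac{\mM(\varphi)}{d}+\frac n2\log b+C .
\end{equation}

Let $\bar\sB$ be $\beta\sL+\sK$ with the metrics $\Phi_\sigma$, and put $c_0=\lceil\log q\rceil$. By Lemma \ref{denom}, $q^QW(s_I)$ is an integral section of $Q\sB$ of norm at most $e^{c_0Q-\lambda_I}$. Multiply these sections by the sections defining $\psi_j$. Proposition \ref{minima} then gives, for every integer $\gamma\ge1$,
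\[
(\Psi_r-c_0+\gamma\psi_j)^{n+1}\le(\bar\sB+\gamma\bar\sL)^{n+1}/d .
\]
Let $j\to\infty$. The coefficients of the polynomial in $\gamma$ on the left increase to finite limits, and the leading coefficients of the two sides become equal. Letting $\gamma\to\infty$, we can therefore compare the coefficients of $\gamma^n$. By monotonicity we get, for every $j$,
\begin{equation}\label{mixed}
\Psi_r\cdot\psi_j^n\le\bar\sB\cdot\bar\sL^n/d+c_0V .
\end{equation}

Next apply Lemma \ref{wron} to the basis $e^{\lambda_i}s_i$ at each $\sigma$. Since $\sum_ie^{2\lambda_i}|s_i|^2\le Ne^{kh_\sigma}$ with $N=h^0(X,kL)$, the volume form $e^{\Phi_\sigma-\beta h_\sigma}$ has mass at most $CN^{(n+1)/r}b^n$. This is at most $Cb^n$ for large $r$. By Jensen's inequality,
\[
(\bar\sB-\beta\bar\sL-\bar\sK)\cdot\bar\sL^n=\frac V2\sum_\sigma\int\log\frac{e^{\Phi_\sigma-\beta h_\sigma}}{\MA_\sigma}\,\MA_\sigma\le\frac{dV}{2}(n\log b+C).
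\]
On the other hand,
\[
\Psi_r\cdot\psi_j^n=\beta\psi_j^{n+1}+K_X\cdot\psi_j^n+V\int(\Psi_r-\beta\psi_j)\,d\mu_j .
\]
Insert these two formulas into \eqref{mixed} and use \eqref{height}. This gives \eqref{arith} up to the error $V^{-1}(\beta-\frac{\bar S}{n+1})(\bar\sL^{n+1}/d-\psi_j^{n+1})$, which is independent of $r$ and tends to $0$ as $j\to\infty$.

\medskip\noindent
{\bf Step 3: From Wronskians to entropy.}
Let $\Sigma$ and $m$ be as in Lemma \ref{disc}, with $m\ge T$. We claim that for all large $j$ one can assign a valuation $v'\le v$ to each $v$ in the finite support of $\mu_j$, so that
\begin{gather}
\mu_j\{v;\ v'(s)\ne v(s)\mbox{ for some }s\in\Sigma\}\le1/m,\label{bad}\\
\int A(v')\,d\mu_j(v)+\mN(\psi_j)\le\frac{\mM(\varphi)}{d}+a\log m+C.\label{key}
\end{gather}

Take $\mG$ and $m'$ from Lemma \ref{disc}. By \eqref{CLN} there is an integer $T'\le Cm^a$, independent of $j$, with the following property: outside a set of $\mu_j$-measure at most $1/m$, all the sections $p_i$ occurring in $\mG$ satisfy $v(p_i)\le T'$. For $v$ outside this set, choose $g$ and $v'$ by Lemma \ref{disc}(i). For $v$ in it, choose $g$ by Lemma \ref{disc}(ii) and let $v'$ be trivial. Then \eqref{bad} holds, and in both cases
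\begin{equation}\label{choice}
v(z)=0,\qquad v(p_i)\le T',\qquad A(v')\le A_g(v).
\end{equation}

For $g\in\mG$ and $c\in\{0,\dots,T'\}^n$ consider the FS potential on $nm'L$
\[
\chi(w)=\sum_{i=1}^n\max\{c_i-w(p_i),0\}\in[0,nT'] .
\]
There are at most $Cm^a$ such potentials. Represent $\psi_j+2T$ and $\chi$ by nef bundles $\mL$ and $\mB$ on $\mX$. By monotonicity, $\mL^{n+1}\ge1$ and $\mL^n\cdot\mB\le Cm^a$.

We show that $b\mL-\mB$ has small base locus, by the argument behind the orthogonality estimate of \cite{BDPP}. Put $x=\mL^n\cdot\mB/(b\mL^{n+1})$, and take $b$ so large that $(n+1)x\le1/2$. Siu's inequality (see \cite{Laz}) gives
\[
\vol(b\mL-\mB)\ge(1-(n+1)x)\,b^{n+1}\mL^{n+1}>0 .
\]
For each component $D$ of $\mX_0$, let $m_D\,o_\chi(v_D)$ be the asymptotic vanishing order of $b\mL-\mB$ along $D$. Subtracting $\sum m_Do_\chi(v_D)D$ does not change the volume. So the Khovanskii-Teissier inequality gives
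\[
(1-x)\,b\mL^{n+1}-V\int o_\chi\,d\mu_j\ge(1-(n+1)x)^{\frac1{n+1}}\,b\mL^{n+1}.
\]
The terms linear in $x$ cancel. Hence $\int o_\chi d\mu_j\le Cx^2b\mL^{n+1}\le Cm^a/b$. We fix $b\le Cm^a$, independent of $j$, such that
\begin{equation}\label{orth}
\sum_\chi\int o_\chi\,d\mu_j\le1 .
\end{equation}

Now fix $v$ in the support of $\mu_j$, with its tuple $g$. Take $c_i=\lfloor v(p_i)\rfloor$, so that $\chi(v)=0$. Let $r$ be large and sufficiently divisible, and $k=br$. The least vanishing order of a section of $r(b\mL-\mB)$ along an invariant divisor is attained by a $\C^*$-eigensection. So there are $u\in H^0(X,(k-rnm')L)$ and $\tau\in\Z$ with
\begin{align}
\tau-w(u)+r\chi(w)&\le k\psi_j(w)\quad\mbox{for all }w,\label{below}\\
\tau-v(u)&\ge k\psi_j(v)-r(o_\chi(v)+1).\label{peak}
\end{align}
For $|\alpha|\le r$ put
\[
u_\alpha=u\prod_{i=1}^np_i^{\alpha_i}z^{m'(r-\alpha_i)}=u\,z^{rnm'}g^\alpha\in H^0(X,kL).
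\]
By \eqref{below} and \eqref{closure}, $u_\alpha\in F^{\tau+c\cdot\alpha-C_j}$. Using the $g_i$ as coordinates at a general point, we find
\[
W((u_\alpha)_\alpha)=\pm(u\,z^{rnm'})^P(dg_1\wedge\dots\wedge dg_n)^Q .
\]
Note that $\sum_{|\alpha|\le r}\alpha_i=Q$ for each $i$. By multilinearity, this Wronskian is a linear combination of the $W(s_I)$ with $\lambda_I\ge P(\tau-C_j)+Q\sum_ic_i$. Since $v(z)=0$, it follows that
\[
Q\Psi_r(v)\ge P(\tau-v(u)-C_j)+Q\sum_i(c_i-v(p_i))+QA_g(v).
\]
Divide by $Q$, and use $P/Q=(n+1)/r$, \eqref{peak} and \eqref{choice}. For $r\ge C_j$ we get
\[
\Psi_r(v)-\beta\psi_j(v)\ge A(v')-(n+1)o_\chi(v)-C .
\]
One $r$ works for the whole support of $\mu_j$. Integrating, and using \eqref{orth} and \eqref{arith}, we obtain \eqref{key}.

\medskip\noindent
{\bf Step 4: Approximation at a polynomial level.}
We use the multiplier ideal approximation of Demailly, in the form given in \cite{BBJ}. Let $\mathfrak{a}_k\subset\mathcal{O}_{X\times\C}$ be the sum over $\lambda\le0$ of $t^{-\lambda}$ times the base ideal of $F^\lambda H^0(X,kL)$. Then $j\psi_j(v)=-\tilde v(\mathfrak{a}_j)$, where $\tilde v$ is the $\C^*$-invariant extension of $v$ with $\tilde v(t)=1$. Its log discrepancy is $A(v)+1$.

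For $l$ a power of $2$, let $\mathfrak{b}_l$ be the asymptotic multiplier ideal $\mathcal{J}(\mathfrak{a}_\bullet^l)$, which equals $\mathcal{J}(\mathfrak{a}_j^{l/j})$ for large $j$. Put $f_l(v)=-\tilde v(\mathfrak{b}_l)$. The standard properties of multiplier ideals \cite{Laz} give the following.
\begin{itemize}
\item By subadditivity and $\mathfrak{a}_l\subset\mathfrak{b}_l$, the functions $f_l/l$ decrease with $l$, and $\psi_j\le f_l/l\le0$ for all $j,l$.
\item By the valuative description of multiplier ideals, $f_l\le l\psi_j+A+1$ for large $j$.
\item By uniform global generation, $(l+m_0)L\otimes\mathfrak{b}_l$ is globally generated, for a constant $m_0=m_0(X,L)$. So $f_l/(l+m_0)$ is an FS potential on $L$, defined by a basis of $H^0(X,(l+m_0)L)$.
\end{itemize}
Thus $\psi=\lim f_l/l$ is bounded. It is psh, being the decreasing limit of $f_l/(l+m_0)+Tm_0/l$. Moreover $\psi_j$ increases to $\psi$ at every divisorial valuation. Put $\mu=\MA(\psi)$.

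For $l\ge T$ let $\Sigma_l$ be the union of the bases defining $f_l$ and $f_{2l}$. We apply Step 3 to $\Sigma_l$, with an integer $m$ such that $l\le m\le Cl^{n+1}$. The function $f_l-\frac12f_{2l}$ is at most $A+1$ and at most $lT$. It takes the same value at $v$ and $v'$ outside the set in \eqref{bad}. Since $\mM(\varphi)\le0$ and $|\mN(\psi_j)|\le CT$, \eqref{key} gives
\[
\int(f_l-\tfrac12f_{2l})\,d\mu_j\le\int(A(v')+1)\,d\mu_j+T\le C(T+\log l)
\]
for large $j$. Let $j\to\infty$, using (b) of Section \ref{prelim}. Then divide by $l$ and sum over $l,2l,4l,\dots$. By monotone convergence, and (b) again,
\begin{equation}\label{rate}
\lim_{j\to\infty}\int(f_l/l-\psi_j)\,d\mu_j=\int(f_l/l-\psi)\,d\mu\le C\,\frac{T+\log l}{l}.
\end{equation}

\medskip\noindent
{\bf Step 5: Conclusion.}
Fix a power of two $l$ with $T^{1/\delta}\le l<2T^{1/\delta}$. Apply Step 3 to $\Sigma_l$ with $j$ large, and let $\mu'$ be the image of $\mu_j$ under $v\mapsto v'$. Since $v'\le v$, we have $\int\theta\,d\mu'\ge\int\theta\,d\mu_j$ for every psh $\theta$. By (a), $\mu'=\MA(\psi')$ for some $\psi'\in\mE^{1,\NA}$.

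Outside the set in \eqref{bad} we have $\psi_j(v')\le f_l(v')/l=f_l(v)/l$. So by \eqref{rate},
\begin{align*}
I(\psi_j,\psi')&=\int(\psi_j-\psi')\,d(\mu'-\mu_j)\le\int\psi_j\,d(\mu'-\mu_j)\\
&\le\int(f_l/l-\psi_j)\,d\mu_j+T/m\le CT/l .
\end{align*}
By \eqref{H1} and \eqref{H2}, $|\mN(\psi')-\mN(\psi_j)|\le CTl^{-\delta}\le C$. Proposition \ref{trusiani} and \eqref{key} now give
\[
0\le\mM^{\NA}(\psi')=\int A(v')\,d\mu_j+\mN(\psi')\le\frac{\mM(\varphi)}{d}+a\log T+C .
\]
Since $T\le\osc\varphi+C$, the theorem follows.
\end{proof}

\section{Proof of Lemma \ref{wron} and Lemma \ref{denom}}\label{secwron}

\begin{proof}[Proof of Lemma \ref{wron}]
In local coordinates and a local frame, regard $\mathbf{s}=(s_1,\dots,s_N)$ as a holomorphic map to $\C^N$. Put $\mathbf{s}_\alpha=\partial^\alpha\mathbf{s}/\alpha!$. The vectors $\mathbf{s}_\alpha$ with $|\alpha|\le r$ are linearly independent, since $kL$ separates $r$-jets. Order the multi-indices by degree and then lexicographically. Let $g_\alpha>0$ be the squared distance from $\mathbf{s}_\alpha$ to the span of the preceding vectors. For $0\le j\le r$ put
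\[
P_j=\binom{n+j}{n},\quad d_j=\binom{n+j-1}{n-1},\quad D_j=\prod_{|\alpha|\le j}g_\alpha,\quad\ell_j=\frac1{d_j}\sum_{|\alpha|=j}\log g_\alpha .
\]
Then $D_j=|\bigwedge_{|\alpha|\le j}\mathbf{s}_\alpha|^2$, and in particular $D_r=\sum_I|W(s_I)|^2$. So $\omega_j=dd^c\log D_j$ is a smooth semipositive form in the class $P_j(kL+\frac j{n+1}K_X)$. Since $j\le k$,
\begin{equation}\label{mass}
\int_X\omega_j^n\le C(P_jk)^n .
\end{equation}
Also $\ell_j$ is the weight of a metric on $kL+\frac jnK_X$. Hence $\nu_j=e^{n(\ell_{j+1}-\ell_j)}$ is a globally defined volume form for $j<r$. We first bound it pointwise.

Choose coordinates in which $\omega_j$ is diagonal at a given point, and put $\Lambda_i=\partial_i\bar\partial_i\log D_j$ there. This is the squared Hilbert-Schmidt norm of the second fundamental form, in the $i$-th direction, of the subbundle spanned by the $\mathbf{s}_\alpha$ with $|\alpha|\le j$. Apply the Gram-Schmidt process at the point, with constant coefficients. For $|\alpha|=j$, the $\partial_i$-derivative of the section indexed by $\alpha$ equals $g_\alpha^{-1/2}(\alpha_i+1)\mathbf{s}_{\alpha+e_i}$ modulo vectors preceding $\mathbf{s}_{\alpha+e_i}$. Therefore
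\begin{equation}\label{sff}
\sum_{|\alpha|=j}(\alpha_i+1)^2\,\frac{g_{\alpha+e_i}}{g_\alpha}\le\Lambda_i .
\end{equation}
Put $p_{\alpha,i}=n(\alpha_i+1)/((n+j)d_j)$. Direct computation gives
\[
\sum_{|\alpha|=j}p_{\alpha,i}=1,\qquad\sum_ip_{\alpha,i}=\frac n{d_j},\qquad\sum_{\alpha+e_i=\gamma}p_{\alpha,i}=\frac n{d_{j+1}}\quad(|\gamma|=j+1).
\]
The last two identities show that
\[
n(\ell_{j+1}-\ell_j)=\sum_i\sum_{|\alpha|=j}p_{\alpha,i}\log\frac{g_{\alpha+e_i}}{g_\alpha}.
\]
For fixed $i$, write
\[
\frac{g_{\alpha+e_i}}{g_\alpha}=\frac{(\alpha_i+1)^2g_{\alpha+e_i}}{p_{\alpha,i}\,g_\alpha}\cdot\frac{p_{\alpha,i}}{(\alpha_i+1)^2}
\]
and apply Jensen's inequality to each factor. With \eqref{sff} this gives
\[
\sum_\alpha p_{\alpha,i}\log\frac{g_{\alpha+e_i}}{g_\alpha}\le\log\Lambda_i+\log\sum_\alpha\frac{p_{\alpha,i}^2}{(\alpha_i+1)^2}=\log\frac{n^2\Lambda_i}{(n+j)^2d_j}.
\]
Hence $\nu_j\le C((n+j)^2d_j)^{-n}\omega_j^n$. As $P_j/d_j=(n+j)/n$, \eqref{mass} yields
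\begin{equation}\label{nuj}
\int_X\nu_j\le C\Big(\frac k{j+1}\Big)^n .
\end{equation}

Summation by parts gives $\log D_r-P\ell_0=\sum_{j<r}(P-P_j)(\ell_{j+1}-\ell_j)$. This means that $\nu=\prod_{j<r}\nu_j^{q_j}$ with $q_j=(P-P_j)/(nQ)$. We have $\sum_jq_j=1$ and $0\le q_j\le2/r$. By H\"older's inequality and \eqref{nuj},
\[
\int_X\nu\le C\Big(\frac kr\Big)^n\exp\Big(\frac{2n}r\sum_{j<r}\log\frac r{j+1}\Big)\le Ce^{2n}\Big(\frac kr\Big)^n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{denom}]
Since $\sX$ is normal, a section is integral if and only if its sup norm for the model metric is at most $1$ at every finite place $\mathfrak{p}$. Use the embedding by $L$. A point $x\in X(\C_{\mathfrak{p}})$ lies in the closed unit polydisc of one of the standard affine charts, say $\{z\ne0\}$. The frame $z$ of $L$ has norm $1$ on that polydisc.

Fix integral generators of the ideal of $X$ in each chart. By smoothness and the Nullstellensatz there is an integer $q_1\ge1$, independent of $\mathfrak{p}$ and $x$, such that some minor of their Jacobian matrix, of size the codimension of $X$, has absolute value at least $|q_1|_{\mathfrak{p}}$ at $x$. Let $y_1,\dots,y_n$ be the affine coordinates complementary to this minor. By Hensel's lemma they identify a neighborhood of $x$ in $X$, contained in the unit polydisc, with an open polydisc of radius $|q_1|_{\mathfrak{p}}^2$ centered at $y(x)$. Cauchy's estimate gives
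\[
|\partial_y^\alpha(u_i/z^k)(x)/\alpha!|_{\mathfrak{p}}\le|q_1|_{\mathfrak{p}}^{-2|\alpha|}.
\]
Only finitely many forms $dy_1\wedge\dots\wedge dy_n$ occur. So one integer $q_2\ge1$ makes each of them an integral section of $\sK$ over its chart. Since $\sum_{|\alpha|\le r}|\alpha|=nQ$, the norm of $W(u_1,\dots,u_P)$ at $x$ is at most $|q_1^{2n}q_2|_{\mathfrak{p}}^{-Q}$. Take $q=q_1^{2n}q_2$.
\end{proof}

\section{Proof of Lemma \ref{disc}}\label{secdisc}

The proof follows Jung's method of iterated discriminants. We thicken the arc defined by $v$ to a formal polydisc on which the sections of $\Sigma$ have constant order. The valuation $v'$ is the Gauss valuation of this polydisc.

Fix finitely many finite maps $\pi=(z:z_1:\dots:z_n):X\to\mathbb{P}^n$, given by sections of $L$, such that each point of $X$ lies in the \'etale locus of $U=\{z\ne0\}\to\C^n$ for one of them. Their choice does not depend on $\Sigma$. It suffices to fix one $\pi$ and treat the valuations centered in this locus. Put $x_i=z_i/z$. A polynomial in $x$ of degree at most $m'$ has the form $p/z^{m'}$ with $p\in H^0(X,m'L)$.

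We include in $\mG$ the $2^n$ tuples $g_i=x_i+\epsilon_i$, $\epsilon_i\in\{0,1\}$. One of them consists of units at the center of $v$, and then $A_g(v)=0$. This proves (ii), and also (i) for the trivial valuation.

\medskip\noindent
{\bf Step 1: The tuples.}
For $s\in\Sigma$ put $F_s=s/z^{\deg s}\in\mathcal{O}(U)$. Its norm under $\pi$ is a nonzero polynomial of degree at most $V\deg s$, divisible by $F_s$ in $\mathcal{O}(U)$. Let $G_n$ be the squarefree part of $x_1$ times the product of these norms. After a linear change of coordinates and scaling, $G_n$ is monic in $x_n$.

For $i=n,\dots,2$, let $G_{i-1}\in\C[x_1,\dots,x_{i-1}]$ be the squarefree part of $x_1$ times the discriminant of $G_i$ with respect to $x_i$. Make it monic in $x_{i-1}$ by a linear change of $x_1,\dots,x_{i-1}$. All $G_i$ have degree at most $Cm^a$. We add to $\mG$ the tuples
\[
g_i=\partial_i^{j_i}G_i,\qquad0\le j_i<\deg_{x_i}G_i .
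\]
Their Jacobian matrices are triangular, so
\begin{equation}\label{tri}
A_g(v)=\sum_i\big(v(g_i)-v(\partial_ig_i)\big).
\end{equation}

\medskip\noindent
{\bf Step 2: The polydisc.}
Let $v$ be divisorial. By homogeneity we may assume that $v=\ord_t$ for an embedding of its valuation ring in $\Bbbk[[t]]$, with $\Bbbk\supset\C$ algebraically closed. Let $\gamma_i\in\Bbbk[[t]]$ be the image of $x_i$. Put
\[
R_i=\bigcup_{e\ge1}\Bbbk[[t^{1/e},w_1,\dots,w_i]],
\]
and write $h(0)$ for the restriction of $h\in R_i$ to $w=0$. Call $h$ {\it monomial} if it is a power of $t$ times a unit. Factors of monomial elements are monomial. We always have $\ord_th\le\ord_th(0)$, with equality if $h$ is monomial.

We construct inductively rational numbers $\rho_i\ge0$ and elements $\Gamma_i\in R_i$ such that
\[
\Gamma_i(0)=\gamma_i,\qquad\Gamma_i-t^{\rho_i}w_i\in R_{i-1},\qquad G_i(\Gamma_1,\dots,\Gamma_i)\mbox{ is monomial}.
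\]
The monic polynomial $G_i(\Gamma_1,\dots,\Gamma_{i-1},Z)$ has monomial discriminant. For $i=1$ the discriminant is a nonzero constant, and for $i>1$ it divides a power of $G_{i-1}(\Gamma)$. The Abhyankar-Jung theorem \cite{PR} states that the roots $\xi_h$ of such a polynomial lie in $R_{i-1}$. Their differences divide the discriminant, so they are monomial.

Put $r_h=\ord_t(\gamma_i-\xi_h(0))$, which is finite because $G_i(\gamma)\ne0$. Number the roots so that $r_1$ is largest, and set
\[
\rho_i=r_1,\qquad\Gamma_i=\gamma_i+\xi_1-\xi_1(0)+t^{\rho_i}w_i .
\]
With $\Delta_h=\xi_1-\xi_h$ we have
\[
\Gamma_i-\xi_h=(\gamma_i-\xi_h(0))+(\Delta_h-\Delta_h(0))+t^{\rho_i}w_i .
\]
Here $\ord_t\Delta_h=\ord_t\Delta_h(0)\ge r_h$. So the last two terms lie in $t^{r_h}(w_1,\dots,w_i)$, and $\Gamma_i-\xi_h$ is monomial. This completes the induction.

Since $\pi$ is \'etale at the center of $v$, the map $\Gamma=(\Gamma_1,\dots,\Gamma_n)$ lifts to a map into $U$ which restricts to the given arc at $w=0$. Define $v'(F)=\ord_t(F\circ\Gamma)$ for $F\in\mathcal{O}(U)$. This is a valuation with $v'\le v$. For $s\in\Sigma$, the element $F_s\circ\Gamma$ divides a power of $G_n(\Gamma)$. So it is monomial, and $v'(s)=v(s)$.

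\medskip\noindent
{\bf Step 3: The log discrepancy.}
By definition \cite{JM}, $A(v')$ is the supremum of the log discrepancies of the monomial retractions of $v'$ on log smooth pairs over $X$. Given such a pair, choose \'etale coordinates $y_1,\dots,y_n$ at the center of $v'$. We take them to be equations of the boundary components through the center, completed by units. Write
\[
dx_1\wedge\dots\wedge dx_n=u\,d\log y_1\wedge\dots\wedge d\log y_n .
\]
The log discrepancy of the retraction is $v'(u)$. Pulling back by $\Gamma$ and differentiating in $w$, we get
\[
t^{\rho_1+\dots+\rho_n}=(u\circ\Gamma)\det\Big(\frac{\partial_{w_h}(y_i\circ\Gamma)}{y_i\circ\Gamma}\Big).
\]
The derivations $\partial_{w_h}$ do not decrease $\ord_t$, so the determinant has nonnegative order. Hence $A(v')\le\sum_i\rho_i$.

Finally, for each $i$,
\[
G_i(\gamma_1,\dots,\gamma_{i-1},\gamma_i+Z)=G_i(\gamma)\prod_h\Big(1+\frac Z{\gamma_i-\xi_h(0)}\Big).
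\]
Suppose that exactly $p\ge1$ roots have $r_h=\rho_i$. Comparing the coefficients of $Z^p$ gives $v(\partial_i^pG_i)=v(G_i)-p\rho_i$. So some $j_i<p$ satisfies $v(\partial_i^{j_i}G_i)-v(\partial_i^{j_i+1}G_i)\ge\rho_i$. For the corresponding tuple, \eqref{tri} gives $A_g(v)\ge\sum_i\rho_i\ge A(v')$. This proves (i). \qed

\section{Examples}\label{examples}

\begin{enumerate}
\item (The logarithm is optimal)
The K-semistable polarized surface $Y$ of Tian-Zhang \cite[Section 4]{TZ} is toric, hence defined over $\Q$. It carries a smooth geodesic ray along which $J$ grows linearly and $\mM=-c\log t+o(\log t)$, with $c>0$. For $n\ge2$ take $X=Y\times\mathbb{P}^{n-2}$ with a product polarization. Products of the metrics in Theorem \ref{main}(\ref{almost}) with the Fubini-Study metric have almost constant scalar curvature, so $X$ is K-semistable. The functionals $\mM$ and $J$ are additive on product metrics. Thus in no dimension $n\ge2$ can $\log(1+J)$ be replaced in Theorem \ref{main} by a function that is $o(\log J)$.

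\item (The filtration in the toric case)
Let $X$ be toric, with its standard model over $\Z$, and let $u$ be the symplectic potential of an invariant metric. The monomial $z^\alpha$ of level $k$ has sup norm $e^{ku(\alpha/k)/2}$, so the filtration by minima is the toric filtration defined by the convex function $u/2$. Donaldson's formula writes $\mM$ as a linear functional of $u$, which is the non-Archimedean Mabuchi energy of $u$, minus the mean of $\log\det D^2u$. The proof of Theorem \ref{oscthm} can be seen as a substitute for this decomposition when there is no symmetry.
\end{enumerate}

\begin{remark}\label{baire}
Removing the number field from Theorem \ref{main} would have a consequence for families. Consider a smooth polarized family over a complex manifold, with smoothly varying reference forms, whose K-semistable fibres form a residual set. For each integer $N$, the set of fibres on which $\mM\ge-N\log(1+J)-N$ is closed, because a K\"ahler potential extends smoothly to nearby fibres. These fibres are K-semistable. If $\ref{semi}\Rightarrow\ref{logbd}$ held for all complex polarized manifolds, then by Baire's theorem one of these sets would have interior. So the K-semistable locus would contain a nonempty open set. We do not know whether this is true for general polarizations.
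\end{remark}

\end{document}
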